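# Retrieval Close to the Information-Theoretic Limit – Linear-Time Construction by Coupling Along a Tree

Claude

*Autonomous unpublished manuscript*

**Abstract.** A retrieval data structure represents a function $f\colon S\to\{0,1\}$ on $m$ keys without storing $S$. It needs at least $m$ bits, and the excess is its *redundancy*. With constant query time, known linear-time constructions have redundancy $m/\operatorname{polylog} m$ at best, while redundancy $O(\log m)$ has required essentially quadratic time.

We give a data structure with $m+O(m^{0.136})$ bits, constant worst-case query time and $O(m)$ expected construction time. The exponent is $\frac{\omega-2}{2\omega-2}+\varepsilon$, where $\omega$ is the exponent of matrix multiplication. It is $\frac14+\varepsilon$ with schoolbook algorithms and becomes arbitrarily small if $\omega=2$. We also reach $m+O(\log m)$ bits in time $O(m^{1.186})$. This second result comes from random binary matrices with rows of logarithmic weight that obey essentially the same full-rank bound as dense random matrices.

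The buckets of our construction are arranged along a tree, and each key is attached to a node and to one of its children. A bucket fills up completely and passes its surplus keys on. Because the children are solved in a suitable order, no record is needed of which keys were passed on.

## 1 Introduction

Let $S$ be a set of $m$ keys and $f\colon S\to\{0,1\}$. A *retrieval data structure* for $f$ supports an operation eval with $\mathrm{eval}(x)=f(x)$ for $x\in S$. Its answer for $x\notin S$ is arbitrary. The standard approach hashes each key to a vector $\mathrm{row}(x)\in\mathbb F_2^n$ and stores a solution $z$ of

$$\langle \mathrm{row}(x),z\rangle=f(x)\qquad(x\in S).\tag{1.1}$$

We want $n$ to be close to $m$, each row to touch few memory words, and the system to be quick to solve.

Random sparse systems that are almost square are not known to be quickly solvable. Walzer [17] showed that *spatial coupling* helps: it makes systems with $k$ ones per row greedily solvable at all densities below the orientability threshold $c^*_{k,1}$. This raises the question of how much space must be given up for a linear-time construction at all. If construction time is ignored, $m+O(\log m)$ bits suffice for constant-time queries [5]. To our knowledge, no construction running in linear or near-linear time has combined such queries with redundancy $m^{1-\Omega(1)}$.

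Throughout, $\omega\in(2,3]$ is any constant such that $k\times k$ matrices over $\mathbb F_2$ can be multiplied in time $O(k^\omega)$. One may take $\omega=2.3714$ [1].

**Theorem 1.1.** *For every $\varepsilon>0$ there are retrieval data structures with constant worst-case query time that use*

1. *$m+O\big(m^{\frac{\omega-2}{2\omega-2}+\varepsilon}\big)$ bits and are constructed in expected time $O(m)$;*
2. *$m+O(\log m)$ bits and are constructed in expected time $O(m^{\omega/2+\varepsilon})$.*

*In particular, the redundancy in (1) can be $O(m^{0.136})$ and the time in (2) can be $O(m^{1.186})$.*

We use a word RAM with $\Theta(\log m)$-bit words and a population count instruction. As in [5, 6, 17], we assume fully random hash functions that take no space and are evaluated in constant time. Their ranges have size $m^{O(1)}$. Logarithms are binary and $m$ is sufficiently large.

### 1.1 Consequences for Data Structures

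**Longer values.** Using $r$ copies of Theorem 1.1 (1), we can store $r$-bit values in $rm(1+O(m^{-0.864}))$ bits, with query time $O(r)$ and expected construction time $O(rm)$. Hu et al. [8] show that, for polynomial-size universes and up to lower-order terms, query time $t$ forces redundancy $m\,e^{-O(t\log m/r)}$. So query time $\Omega(r)$ is unavoidable at our level of redundancy, however long the construction takes.

**Filters.** Store a random $r$-bit fingerprint of each key, and accept a query if its retrieved value equals its fingerprint [4, 14]. This gives a filter with false positive rate $2^{-r}$ and the same three bounds.

### 1.2 Connection to Coding Theory

System (1.1) can also be read as a fountain code. The message is $z\in\mathbb F_2^n$, and packet $x$ carries $\langle\mathrm{row}(x),z\rangle$. LT codes [13] are decoded from $n+O(\sqrt n\log^2n)$ packets, and Raptor codes [15] from $(1+\varepsilon)n$ packets in linear time. The windowed codes of [16] aim at constant overhead, with decoding cost of order $n^{3/2}$.

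Theorem 1.4 below gives a binary code in which each packet is a sum of $O(\log n)$ message bits. Any fixed set of $n+k$ packets, with $k\le\sqrt n$, is decoded in time $O(n^{1.186})$, with failure probability at most $2^{-k}+O(n^{-3})$.

### 1.3 New Results

All our results use the following construction.

**Definition 1.2 (Layout).** A *layout* consists of an integer $J\ge2$, positive integers $q_0,\dots,q_J$ and $M_0,\dots,M_{J-1}$, and powers of two $\rho_1,\dots,\rho_{J-1}\ge2$. We require $q_0=\Theta(m)$ and $q_J=M_0=M_{J-1}=1$.

It describes a rooted tree with levels $0,\dots,J$. A node on level $j$ has $q_j$ *buckets* and, if $j<J$, has $M_j$ ordered children. Levels $1,\dots,J-1$ are called *inner*. Let $p_j=(\rho_1\cdots\rho_j)^{-1}$ for inner levels and $p_0=1-\sum_{j\ge1}p_j$.

Each key is hashed to a level $j<J$ with probability $p_j$, to a uniform *home bucket* on that level, and to a uniform *turn* $i\in\{1,\dots,M_j\}$. The keys with a given home bucket and turn $i$ form a *bundle*. Each bundle is hashed to a uniform bucket of the $i$-th child of its home node. This is the *guest bucket* of its keys. We call the assignment of bundles to buckets the *wiring*.

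Each bucket $B$ stores a bit vector $z_B$, whose length is the *width* of $B$. All buckets of a node have the same width. A key $x$ with home bucket $B$ and guest bucket $B'$ is hashed to a *home vector* $a_x$ and a *guest vector* $b_x$ of the corresponding widths, and

$$\mathrm{eval}(x)=\langle a_x,z_B\rangle+\langle b_x,z_{B'}\rangle.$$

Apart from the vectors $z_B$, we store only $O(1)$ words per *node*. Nothing else is stored per bucket or per key. Suitable layouts give our two main technical results.

**Theorem 1.3.** *Let $\beta\in(0,0.3]$ and $\varepsilon>0$. There is a retrieval data structure with $m+O(m^{\beta+\varepsilon})$ bits, constant worst-case query time, and expected construction time*
$$O\big(m+m^{\omega/2-(\omega-1)\beta+\varepsilon}\big).$$

**Theorem 1.4.** *For every $\varepsilon>0$ and all large $n$ there is a random map $x\mapsto\mathrm{row}(x)\in\mathbb F_2^n$ with the following properties. Let $A$ be the matrix formed by the rows of any $m$ keys, where $|m-n|\le\sqrt n$.*

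1. *Each row is supported on at most six intervals of length $O(\log n)$ and can be computed in constant time.*
2. *$A$ has rank $\min(m,n)$ with probability at least $1-2^{-|m-n|}-O(n^{-3})$.*
3. *With probability $1-O(n^{-3})$, every consistent system $Az=f$ can be solved in time $O(n^{\omega/2+\varepsilon})$.*

*Proof of Theorem 1.1.* We may assume $\varepsilon\le0.1$. For (1), apply Theorem 1.3 with $\varepsilon/2$ in place of $\varepsilon$ and with $\beta=\frac{\omega-2}{2\omega-2}+\frac\varepsilon2$. The exponent of the second term in the running time is $1-(\omega-2)\varepsilon/2\le1$.

For (2), apply Theorem 1.4 with $n=m+2$ and repeat with fresh hash functions until the system is solved. The layout used there has $O(1)$ levels, so its description takes $O(\log m)$ bits. ∎

### 1.4 Comparison with Previous Constructions

| Construction | Redundancy | Query | Construction time |
|---|---|---|---|
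| Peeling [3] | $0.23m$ | $O(1)$ | $O(m)$ |
| Spatial coupling [17] | $(1/c^*_{k,1}-1+\varepsilon)m$ | $O(k)$ | $O(km)$ |
| Tabulated small systems [14] | $m/\operatorname{polylog}m$ | $O(1)$ | $O(m)$ |
| Bumped ribbon, width $u=O(\log m)$ [6] | $O(m\log u/u^2)$ | $O(1)$ | $O(um)$ |
| Two random blocks [5] | $O(\log m)$ | $O(1)$ | $\tilde O(m^2)$ |
| The same, split into $R$ chunks [5] | $\tilde O(R)$ | $O(1)$ | $\tilde O(m^2/R)$ |
| **Theorem 1.1 (1)** | $O(m^{0.136})$ | $O(1)$ | $O(m)$ |
| **Theorem 1.1 (2)** | $O(\log m)$ | $O(1)$ | $O(m^{1.186})$ |

The results of [8] concern the trade-off between space and query time. A recent overview of retrieval is given in [9].

### 1.5 The Technique of Ordered Bumping

A bucket wastes no space if it receives more equations than it has variables, keeps a basis, and *bumps* the remaining keys to another structure. In [6], each bucket records which keys it bumped, and these records dominate the redundancy.

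We omit the records. Every query adds the contribution of its guest bucket, whether or not the key was bumped. This appears to be circular. The value to be stored for a bumped key depends on the home bucket, which in turn depends on what the kept keys read from their guest buckets. The turns break the cycle. A bucket keeps keys greedily in order of their turns, and the children are solved in the same order. The only remaining dependencies lie within a bundle, and a bundle travels to a single bucket.

To see the gain, ignore logarithmic factors. A bucket with $M^2$ incoming equations has load fluctuations of order $M$, so about $M$ home keys are enough to fill it exactly. With $M$ turns, bundles have constant size. One problem of size $m$ therefore becomes $M$ problems of size $m/M^2$, at a price of $M$ stored widths. Ordinary splitting into chunks gives $M$ problems of size $m/M$ for the same price. Once the subproblems are small enough, we finish each of them in time about its size to the power $\omega/2$.

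Several ingredients come from earlier work. Attaching keys to adjacent levels follows the idea of spatial coupling [17]. Overloading and bumping come from [6], rows with two random blocks from [5], and table lookups for small systems from [14]. Sparse matrices organised along a tree appear in the dictionary of [10]. The exponent $\omega/2$ arises as in nested dissection [2, 12]. Ordered bumping is, to our knowledge, new.

### 1.6 Outline

Section 2 describes the construction algorithm. Section 3 shows that it succeeds with high probability, and Section 4 bounds its running time. Sections 5 and 6 choose the layouts for Theorems 1.3 and 1.4.

## 2 The Bumping Process

Let $\lambda$ be an integer with $|\lambda-\log m|\le2$, and let $C$ be a sufficiently large integer constant. We use the following quantities.

- $P_j$ is the number of nodes on level $j$.
- $N_j=mp_j$, $\sigma_j=N_j/P_j$ and $\Delta_j=\sigma_j/q_j$ are the expected numbers of home keys of level $j$, of one of its nodes and of one of its buckets.
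- $\mu_j=\Delta_{j-1}/M_{j-1}$ is the expected size of a bundle entering level $j$, and $G_j=\max(1,\mu_j)$.

An inner node on level $j$ receives $q_{j-1}$ bundles. Since $N_{j-1}\le\rho_jN_j$, its expected number of guests is

$$q_{j-1}\mu_j\le\rho_j\sigma_j=q_j\rho_j\Delta_j.\tag{2.1}$$

We consider only *admissible* layouts, meaning that

$$\Delta_j\ge C\rho_jG_j\lambda\qquad\text{on all inner levels.}\tag{2.2}$$

Such a layout has $O(m)$ buckets. We drop the index $j$ when the level is clear.

A possibly empty initial segment of the inner levels is designated as *tabulated*. These levels must have $\rho_j=2$, $M_j=3\lambda^6$ and $\Delta_j\le8C\lambda$. All other inner levels are *ordinary*. Tabulated levels serve only to remove polylogarithmic factors from the running time.

### 2.1 Widths and Vectors

Let $d_v$ be the number of keys bumped to node $v$. It is known once the previous level has been processed. All random choices below are made by independent hash functions.

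**Root.** Its buckets have width $0$.

**Ordinary nodes and leaves.** The buckets of an ordinary node have width
$$s=\lceil\hat d_v/q+\Delta/5\rceil,$$
where $\hat d_v\ge0$ is any estimate with $|\hat d_v-d_v|\le\sigma/100$. A leaf has width $d_v+4\lambda$. Until Section 6 we take $\hat d_v=d_v$.

In both cases, all vectors are *two-block vectors*, defined as follows. Let $\ell=20\lambda$ and divide the $s$ coordinates into $L=\lfloor s/\ell\rfloor$ blocks of length $\ell$ and a remainder. Pick two blocks independently and uniformly, or none if $L=0$. Fill the picked blocks and the remainder with uniform bits, and all other coordinates with zeros.

**Tabulated nodes.** Let $\tau=\lfloor\sqrt\lambda/2\rfloor$. A bucket has a *main part* of width $s'$ and a *spare part* of width $s''$. These widths are $d_v/q+\Delta/10$ and $\Delta/10$, each rounded up to a multiple of $\tau$. Both parts are divided into *strips* of length $\tau$. A *strip vector* in a part has uniform bits in one uniformly chosen strip of that part and is zero elsewhere.

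A guest vector is a strip vector in the main part plus a uniform vector on the spare part. A home vector depends on the key's turn:

- In the first third of the turns, it is a strip vector in the spare part.
- In the second third, it is a strip vector in the main part.
- In the last third, it is uniform on the entire bucket.

### 2.2 The Two Passes

The **first pass** ignores $f$ and processes the levels from the root downwards. Every key $x$ bumped into a bucket $B$ arrives with a *constraint row* $c_x$, defined below. List these rows first, followed by the home vectors of $B$ sorted by turn. A home key is *kept* if its vector lies outside the span of all vectors listed before it. Otherwise it is *bumped* to its guest bucket. In particular, the root bumps all its keys.

For a bumped home key $x$ we can write

$$a_x=\sum_{x'\in I(x)}c_{x'}+\sum_{x'\in E(x)}a_{x'}+\sum_{x'\in K(x)}a_{x'}.\tag{2.3}$$

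Here $I(x)$ consists of keys bumped into $B$, $E(x)$ of kept keys with an earlier turn than $x$, and $K(x)$ of kept keys with the same turn as $x$. The keys in $K(x)$ belong to the bundle of $x$ and so share its guest bucket. We define

$$c_x=b_x+\sum_{x'\in K(x)}b_{x'}.\tag{2.4}$$

A leaf bucket is *good* if its constraint rows are linearly independent. An inner bucket is *good* if its constraint rows are linearly independent and, together with its home vectors, span the whole space.

The **second pass** calls the following procedure on the root. A call $\mathrm{solve}(v)$ is given a target bit $t_x$ for each key $x$ bumped to $v$.

1. For the children $v_1,v_2,\dots$ of $v$, in this order:
   - For each bumped home key $x$ of $v$ with turn $i$, set
   $$t_x=f(x)+\sum_{x'\in I(x)}t_{x'}+\sum_{x'\in E(x)}\big(f(x')+y_{x'}\big)+\sum_{x'\in K(x)}f(x').\tag{2.5}$$
   - Call $\mathrm{solve}(v_i)$.
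   - For each home key $x$ of $v$ with turn $i$ and guest bucket $B'$, compute $y_x=\langle b_x,z_{B'}\rangle$.
2. For each bucket $B$ of $v$, choose $z_B$ such that $\langle c_x,z_B\rangle=t_x$ for all keys bumped into $B$, and $\langle a_x,z_B\rangle=f(x)+y_x$ for all kept home keys of $B$.

**Lemma 2.1.** *If all inner and leaf buckets are good, the second pass produces a correct retrieval data structure. The widths of all buckets sum to $m+4\lambda P_J$.*

*Proof.* The values $y_{x'}$ in (2.5) belong to earlier turns and are therefore available. The rows in step 2 are linearly independent, so $z_B$ exists.

A kept key evaluates correctly by step 2. For a bumped key $x$, step 2 in its guest bucket and (2.4) give $y_x+\sum_{x'\in K(x)}y_{x'}=t_x$. Step 2 in its home bucket $B$ and (2.3) give
$$\langle a_x,z_B\rangle=\sum_{x'\in I(x)}t_{x'}+\sum_{x'\in E(x)\cup K(x)}\big(f(x')+y_{x'}\big).$$
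Adding these identities and using (2.5) yields $\langle a_x,z_B\rangle+y_x=f(x)$.

The width of a good inner bucket equals the number of keys bumped into it plus the number of keys it keeps. A leaf is wider than this by $4\lambda$. Every key is counted exactly once. ∎

## 3 Analysis of Loads and Ranks

We first expose the home buckets and turns of all keys. Then, level by level, we expose the wiring into the level, followed by the home and guest vectors that live in its buckets.

An inner level is *balanced* if every bucket of every node $v$ on it satisfies the following.

- **(B1)** The number of keys bumped into it is within $\Delta/100$ of $d_v/q$.
- **(B2)** It has at most $2\rho\Delta$ guests.
- **(B3)** Its number of home keys is within $\Delta/100$ of $\Delta$. On tabulated levels, the number in each third of the turns is also within $\Delta/100$ of $\Delta/3$.

Level $J$ is *balanced* if each leaf has at most $2\sigma_{J-1}$ guests. Whether a level is balanced is decided before its vectors are exposed.

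**Lemma 3.1.** *With probability $1-O(m^{-3})$, all levels $1,\dots,J$ are balanced.*

*Proof.* By Chernoff bounds, (2.1) and (2.2), each of the following fails with probability at most $m^{-4}$: condition (B3) for a given bucket, the condition for a given leaf, and the bound $\frac32\rho\sigma$ on the number of guests of a given inner node.

Now fix a bucket $B$ of an inner node. For each bundle $u$ entering the node, let $g_u$ be its size and let $\xi_u$ indicate that it is wired to $B$. Let $d_u$ denote the number of bumped keys in $u$ when proving (B1), and let $d_u=g_u$ when proving (B2). It suffices to show that
$$X=\sum_u d_u(\xi_u-1/q)$$
satisfies $|X|\le\Delta/100$, except with probability $O(m^{-4})$.

Given all $d_u$ and $g_u$, the $\xi_u$ are independent with mean $1/q$. Using $e^y\le1+y+y^2e^{|y|}$ and $d_u\le g_u$, we obtain for $|\theta|\le1/G$
$$\mathbb E\,e^{\theta X}\le\mathbb E\prod_u\Big(1+\frac{\theta^2}{q}g_u^2e^{g_u/G}\Big)\le\prod_u\Big(1+\frac{\theta^2}{q}\mathbb E\big[g_u^2e^{g_u/G}\big]\Big).$$
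The second step holds because multinomial counts are negatively associated [7] and the factors are nonnegative and increasing.

Each $g_u$ is binomial with mean $\mu\le G$, and $G\ge1$. Differentiating its moment generating function twice gives
$$\mathbb E\big[g_u^2e^{g_u/G}\big]\le(e\mu+e^2\mu^2)e^{e-1}\le60\mu G.$$
With (2.1) we get $\mathbb E\,e^{\theta X}\le\exp(60\theta^2G\rho\Delta)$. Choosing $\theta=\pm1/(12000\rho G)$ shows that
$$\Pr[|X|>\Delta/100]\le2\exp\big(-\Omega(\Delta/(\rho G))\big),$$
which is at most $m^{-4}$ by (2.2). A union bound over the $O(m)$ buckets completes the proof. ∎

If we condition on the guest vectors of the kept keys, then by (2.4) the constraint rows are independent guest vectors plus fixed offsets. We therefore need a version of the rank bound of [5] that tolerates offsets.

**Lemma 3.2.** *Let $s\le m^2$. Consider a $d\times s$ matrix that is the sum of a fixed matrix and a matrix whose rows are independent two-block vectors. Its rank is less than $\min(d,s)$ with probability at most $2^{-|d-s|}+m^{-4}$.*

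*Proof.* Let $z\ne0$. If $z$ is nonzero on the remainder, a row is orthogonal to $z$ with probability $1/2$. If $z$ vanishes on the remainder and on exactly $i<L$ blocks, this probability is at most $(1+(i/L)^2)/2$. Hence the number $Z$ of nonzero vectors in the right kernel satisfies
$$\mathbb EZ\le2^{s-d}+\sum_{i=1}^{L-1}\binom Li2^{(L-i)\ell}\Big(\frac{1+(i/L)^2}{2}\Big)^d.$$
Put
$$\Gamma=\sum_{i=1}^{L-1}\binom Li2^{-i\ell}\big(1+(i/L)^2\big)^{L\ell}.$$

If $d\ge s$, then $d\ge L\ell$, so $\Pr[Z>0]\le2^{s-d}+\Gamma$.

If $d\le s$, the left kernel has $2^{d-s}(Z+1)$ elements. Since $(1+y^2)^d\le2^{s-L\ell}(1+y^2)^{L\ell}$ for $y\in[0,1]$, its expected size is at most $1+2^{d-s}+\Gamma$. So it is nontrivial with probability at most $2^{d-s}+\Gamma$.

It remains to bound $\Gamma$. The function $\log(1+y^2)$ is convex on $[0,1]$. It equals $0$ at $0$, is less than $1/3$ at $1/2$, and equals $1$ at $1$. It is therefore at most $y-\min(y,1-y)/3$. The $i$-th term of $\Gamma$ is thus at most $(L2^{-\ell/3})^{\min(i,L-i)}$, and $\Gamma\le4L2^{-\ell/3}\le m^{-4}$. ∎

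**Lemma 3.3.** *Condition on any outcome, up to the wiring into level $j$, for which level $j$ is balanced. Then each bucket on that level is good with probability $1-O(m^{-4})$.*

*Proof.* Let the bucket have $d$ constraint rows and width $s$. Condition on the guest vectors of the kept keys.

For a leaf, the claim is Lemma 3.2. For an ordinary bucket, (B1) and (B3) show that $d\le s-\Delta/6$, and that there are at least $s+\Delta/2$ rows once the home vectors are included. Two applications of Lemma 3.2 give the claim.

Now consider a tabulated bucket. We have $d\le4\Delta$ and $d\le s'\le5\Delta$. Let $T=s'/\tau$, and let $k_i$ be the number of bumped guests that choose the $i$-th main strip. Each $k_i$ has mean and variance at most $\tau$. Hence
$$Y=\sum_{i=1}^T\max(0,k_i-\tau)$$
has mean at most $T\sqrt\tau=o(\Delta)$. Changing one key's strip changes $Y$ by at most $1$. By McDiarmid's inequality, $Y\le\Delta/30$ except with probability $e^{-\Omega(\Delta)}$.

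Fix such a choice of strips. A nonempty set of bumped guests that occupies $h$ strips has constraint rows summing to zero with probability at most $2^{-s''-h\tau}$. The probability of a linear dependency is therefore at most
$$2^{-s''}\prod_{i=1}^T\big(1+2^{k_i-\tau}\big)\le2^{-s''+T+Y}\le2^{-\Delta/20}.$$

If there is no dependency, the constraint rows span a subspace of codimension $s-d\le\Delta/4$. The last third of the turns supplies at least $0.32\Delta$ uniform vectors. They span the quotient except with probability $2^{-0.07\Delta}$. Since $\Delta\ge C\lambda$, all three failure probabilities are at most $m^{-4}$. ∎

## 4 Running Time

An *attempt* runs the two passes. It checks that a level is balanced before doing any linear algebra on it, and it aborts when it meets an unbalanced level or a bucket that is not good.

We use the following fact [11]. For a matrix with at most $k$ rows and columns, one can in time $O(k^\omega)$ find the rows that lie outside the span of their predecessors, solve a consistent system, and compute the inverse if it exists.

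**Lemma 4.1.** *A bucket whose width, number of guests and number of home keys are at most $k$ can be handled in total time $O(k^\omega)$ over both passes.*

*Proof.* One matrix product forms the constraint rows (2.4). The fact above identifies the kept keys and tests whether the bucket is good. In a good inner bucket, the constraint rows and the kept home vectors form an invertible matrix. Multiplying the bumped home vectors by its inverse gives the coefficients in (2.3). The second pass then takes time $O(k^2)$. At a leaf, we solve a single system. ∎

**Lemma 4.2.** *A tabulated bucket can be handled in expected time $O(\lambda)$, given a global table that is built in time $o(m)$.*

*Proof.* Call the bucket *easy* if the following hold.

- **(E1)** Each key $x$ bumped into it has $K(x)=\emptyset$, and its home keys have distinct turns.
- **(E2)** In each main strip, the strip vectors of the bumped guests are linearly independent.
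- **(E3)** Each spare strip is spanned by home vectors from the first third. Each main strip is spanned by the vectors in (E2) together with home vectors from the second third.

*Buckets that are not easy are rare.* Two home keys share a turn with probability $O(\Delta^2/M_j)=O(\lambda^{-4})$. On level 1, the first half of (E1) always holds, because the root keeps no keys. On later tabulated levels, it holds unless some entering bundle has two or more keys. There we have $\mu=O(\lambda^{-5})$, so by (2.1) the expected number of such bundles is at most $(2\Delta/\mu)\mu^2=O(\lambda^{-4})$.

Next assume that the level is balanced, and let $d$ be the number of bumped guests. Then
$$d\le s'-0.09\Delta,\qquad d+0.32\Delta\ge s'+0.2\Delta,\qquad0.32\Delta\ge3s'',\qquad s'\le5\Delta.$$
So for some constant $c>0$, the number of vectors in a strip is binomial with mean at most $(1-c)\tau$ in (E2), and with mean at least $(1+c)\tau$ in (E3). A matrix of $k$ uniform vectors in $\mathbb F_2^\tau$ has full rank except with probability $2^{-|k-\tau|}$. By Chernoff bounds, (E2) or (E3) fails with probability $O(\lambda)e^{-\Omega(\tau)}=O(\lambda^{-4})$.

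A bucket that is not easy costs $O(\lambda^3)$ by Lemma 4.1. Its contribution to the expectation is $o(1)$.

*Easy buckets take time $O(\lambda)$.* For each strip we maintain a list of at most $\tau$ independent equations in its $\tau$ variables. A table lookup tells us whether a new vector lies in their span and, if it does, which value they imply for it. A second lookup solves a complete list. The index has $\lambda/4+O(\sqrt\lambda)$ bits, so the table is built in time $o(m)$. With it, we can test in time $O(\lambda)$ whether a bucket is easy.

By (E2), every nontrivial combination of constraint rows has a nonzero main part. A key from the first third is therefore bumped exactly when its vector depends on earlier vectors in its spare strip. After the first third, the whole spare part is spanned. A key from the second third is therefore bumped exactly when its vector depends on the earlier strip vectors in its main strip, including those of the bumped guests. All keys from the last third are bumped. Each decision takes constant time, and all resulting sets $K(x)$ are empty by (E1).

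In the second pass, (2.5) says that $t_x$ is $f(x)$ plus the value of $\langle a_x,z_B\rangle$ implied by the equations known so far. During the first third, this is one lookup. We then solve the spare strips, substitute the result into the $O(\lambda)$ constraints at constant cost each, and insert these constraints into the main strips. During the second third, each key again needs one lookup. After that $z_B$ is determined, and each remaining target is an inner product of $O(1)$ words. ∎

**Proposition 4.3.** *Every admissible layout gives a retrieval data structure with constant worst-case query time, $m+O(\lambda\sum_jP_j)$ bits, and expected construction time*
$$O\Big(m+\sum_{j\text{ ordinary}}N_j\rho_j^\omega\Delta_j^{\omega-1}+P_J\,\sigma_{J-1}^\omega\Big).$$

*Proof.* By Lemmas 3.1 and 3.3, an attempt succeeds with probability $1-O(m^{-3})$. After a failure we start again with fresh hash functions.

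Radix sort groups the keys by bucket and by turn in time $O(m)$. Empty bundles are never visited. By Lemma 4.2, the tabulated levels cost $O(\sum_jN_j)=O(m)$ in expectation. An ordinary level has $N_j/\Delta_j$ buckets, to which Lemma 4.1 applies with $k=O(\rho_j\Delta_j)$. For leaves it applies with $k=O(\sigma_{J-1})$.

We concatenate the vectors $z_B$ without padding. We also store the parameters of each level and, for each node, its widths and starting address. Lemma 2.1 gives correctness and the space bound.

A query finds its level from the lowest set bit of a hash value. Position $\log(\rho_1\cdots\rho_j)$, counted from 1, means level $j$, and every other outcome means level 0. A stored mask of these positions and a population count give $j$ in constant time. The query then reads the entries of two nodes and $O(1)$ intervals of $O(\lambda)$ bits. ∎

## 5 Choosing the Layout

Fix $0<\delta\le1/100$ and let $\lambda=\lceil\log m\rceil$ and $q_0=m$, so that $G_1=1$. We build layouts one level at a time. After choosing $\rho_j$, we put
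$$D_j=2C\rho_jG_j\lambda,\qquad q_j=\lfloor\sigma_j/D_j\rfloor.$$
This is allowed when $\sigma_j\ge D_j$. It gives $D_j\le\Delta_j\le2D_j$, so (2.2) holds with a factor of 2 to spare.

Let $\rho$ be a power of two with $\lambda^{1/\delta}\le\rho\le2m^\delta$. A *merging level* is an ordinary level with $\rho_j=\rho$ and $M_j=1$. To *finish* a partial layout, we append merging levels for as long as this is allowed, and then append the leaves.

**Lemma 5.1.** *Suppose that the first merging level has $P$ nodes, $G_j=1$ and $\sigma_j=\sigma/\rho$, where $m^{1/3}\le\sigma\le m$. Then there are between $1$ and $\log m/\log\rho$ merging levels. Together with the leaves, they contribute $O(P\sigma^{\omega/2}m^{8\delta})$ to the running time.*

*Proof.* The first merging level is allowed because $\sigma\ge2C\rho^2\lambda$. Each level divides $\sigma_j$ by $\rho$, which bounds the number of levels.

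On the first merging level, $\sigma_j\Delta_j\le4C\lambda\sigma$. On later ones, $G_j=\Delta_{j-1}$, and so
$$\sigma_j\Delta_j\le4C\lambda\,\sigma_{j-1}\Delta_{j-1}.$$
Since $4C\lambda\le\rho^{2\delta}$, all merging levels satisfy $\sigma_j\Delta_j\le\sigma m^{2\delta}$. As $\Delta_j\le\sigma_j$, they also satisfy $\Delta_j\le\sqrt\sigma\,m^\delta$. Each of them therefore contributes
$$P\rho^\omega(\sigma_j\Delta_j)\Delta_j^{\omega-2}=O\big(P\sigma^{\omega/2}m^{6\delta}\big).$$

No further level was allowed after level $J-1$, so $\sigma_{J-1}/\rho<2C\rho\Delta_{J-1}\lambda$. Hence
$$\sigma_{J-1}^2\le2C\rho^2\lambda\,\sigma_{J-1}\Delta_{J-1}\le\sigma m^{5\delta},$$
and the leaves contribute $O(P\sigma^{\omega/2}m^{7.5\delta})$. ∎

*Proof of Theorem 1.3.* Let $\delta=\min(\varepsilon/10,1/100)$, and let $\rho$ be the least power of two that is at least $\lambda^{1/\delta}$. The layout has three parts.

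1. It starts with $t=7\log\rho$ tabulated levels, so $N_t=m/\rho^7$.
2. Next come $a$ ordinary levels with $\rho_j=\rho$ and $M_j=4C\rho\lambda$. Here $a$ is minimal subject to $\Lambda:=\rho^a\ge m^\beta$.
3. We then finish the layout.

In the first two parts, $G_j=1$ implies $\Delta_j\le M_j$ and hence $G_{j+1}=1$. So $G_j=1$ up to and including the first merging level. In particular, the tabulated levels have $\Delta_j\le8C\lambda$, as required.

The first merging level has $P=(3\lambda^6)^t(4C\rho\lambda)^a$ nodes. Since $t=O(\log\log m)$ and $\Lambda=m^{\beta+o(1)}$, we have
$$\Lambda\le P\le m^{o(1)}\Lambda^{1+2\delta}\le m^{\beta+\delta}.$$
In the notation of Lemma 5.1,
$$\sigma=\frac{m}{\rho^7\Lambda P}\ge m^{1-2\beta-\delta-o(1)}\ge m^{1/3}.$$
All earlier inner levels have $\sigma_j\ge\sigma$ and polylogarithmic $D_j$, so they are allowed.

We now apply Proposition 4.3. There are $O(\lambda)$ levels with at most $P$ nodes each, so the redundancy is $O(\lambda^2P)=O(m^{\beta+\varepsilon})$. The second part of the layout costs $O(N_t\rho^3(\rho\lambda)^2)=O(m)$. For the third part,
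$$P\sigma^{\omega/2}=(P\sigma)\,\sigma^{\omega/2-1}\le\frac m\Lambda\Big(\frac m{\Lambda^2}\Big)^{\omega/2-1}\le m^{\omega/2-(\omega-1)\beta},$$
and Lemma 5.1 gives the claimed time. ∎

## 6 Fixing the Widths in Advance

So far, the widths depend on the key set. When the tree is a path, they can be chosen beforehand.

*Proof of Theorem 1.4.* Let $\delta=\min(\varepsilon/10,1/100)$, and let $\rho$ be the least power of two that is at least $n^\delta$. Take the layout for $n$ keys obtained by finishing directly after the root. Lemma 5.1 applies with $P=1$ and $\sigma=n$, and there are $O(1)$ levels.

In this proof, $N_j$, $\Delta_j$ and $\lambda$ refer to $n$ keys. With $m$ keys, all expectations change by a factor of $1+o(1)$, so the layout remains admissible and the margins in Lemma 3.3 are preserved.

Write $s_j$ for the width on level $j$ and $W_j=\sum_{i<j}q_is_i$. Define recursively
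$$\hat d_j=N_0+\dots+N_{j-1}-W_j,\qquad s_j=\lceil\hat d_j/q_j+\Delta_j/5\rceil\quad(1\le j<J),$$
and give the leaf width $s_J=\hat d_J=n-W_J$. These numbers are nonnegative, because $\hat d_1=N_0$ and $\hat d_{j+1}\ge\frac45N_j-q_j$. The widths depend only on $n$ and sum to $n$. Let $\mathrm{row}(x)$ consist of $a_x$ and $b_x$, placed in their buckets. Property (1) is immediate.

Let $X_j$ count the keys whose home level is less than $j$. If all inner buckets on those levels are good, then exactly $d_j=X_j-W_j$ keys are bumped to level $j$. By Hoeffding's inequality, with probability $1-O(n^{-3})$ all $j$ satisfy
$$|X_j-(N_0+\dots+N_{j-1})|\le3\sqrt{n\lambda}.$$
The products $N_j\Delta_j$ increase along the inner levels. Each inner level therefore satisfies
$$N_j^2\ge N_j\Delta_j\ge N_1\Delta_1\ge2Cn\lambda.$$
For large $C$ this gives $|d_j-\hat d_j|\le N_j/200$, so $\hat d_j$ is a valid estimate. Applying Lemma 3.1, and Lemma 3.3 level by level, we find that with probability $1-O(n^{-3})$ all levels are balanced and all inner buckets are good. Assume that this is the case.

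There is only one turn, so all sets $E(x)$ are empty. Equations (2.3)–(2.5) then describe elementary row operations on $Az=f$. They produce a block triangular system with one invertible diagonal block per inner bucket, followed by the $d_J\times s_J$ system at the leaf.

Thus the rank of $A$ is $W_J$ plus the rank of the leaf system. Since $d_J-s_J=m-n$, Lemma 3.2 gives (2). If $Az=f$ is consistent, then so is the leaf system, and the second pass finds a solution. Lemmas 4.1 and 5.1 bound the time by $O(n^{\omega/2+8\delta})$, which gives (3). ∎

## 7 Conclusion

For retrieval with constant query time, insisting on a linear-time construction costs at most $O(m^{0.136})$ bits. If the exponent of matrix multiplication is 2, it costs only $O(m^\varepsilon)$ bits for every $\varepsilon>0$.

We have not achieved linear time and redundancy $O(\log m)$ simultaneously. The obstacle in our approach is the dense system of dimension about $\sqrt m$ at the end of the path in Section 6. We do not know whether it can be avoided or given enough structure to be solved faster.

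Our constants are large, and we make no claim about practical performance. Ordered bumping itself is simple, however, and needs neither tables nor fast matrix multiplication. It would be worth testing whether one or two levels of it can replace the per-bucket records in existing retrieval data structures and filters.
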